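# The height exponent of directed animals and coupled squared Bessel flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniform directed animal with $n$ sites has height $n^{\nu+o(1)}$, where $\nu$ lies strictly between $1/2$ and $1$ and is the same on the square and triangular lattices. Thus the longitudinal size exponent, studied numerically since 1982, exists and is non-trivial. We embed the animal in an infinite random heap of dimers, whose order is described by two branching flows driven by the same noise. Their scaling limit is the pair of coupled squared Bessel flows of Aïdékon, Shi and Wang, at the boundary value $\delta=2$ of its parameter.

## 1 Introduction

A *directed animal* on the square lattice is a finite set $A\subset\mathbb Z_+^2$ that contains the origin, and in which every other site $(i,j)$ has one of the predecessors $(i-1,j)$, $(i,j-1)$. On the triangular lattice, the predecessor $(i-1,j-1)$ is also allowed. The *height* of $A$ is
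$$\mathrm{ht}(A):=1+\max\{i+j:(i,j)\in A\}.$$

Directed animals can be counted exactly, and their transverse width is of order $\sqrt n$, where $n$ is the number of sites [Dh82, HN83, GV88]. These solutions do not keep track of the height. It has been predicted since [NDV82] that the typical height is $n^{\nu+o(1)}$ for a universal exponent $\nu$. The value $9/11$ was proposed there, and a later series analysis gave $\nu\approx0.8172$ [CG94]. The local limit of uniform animals was constructed in [HMS24]. To our knowledge, the existence of $\nu$ has remained open, as has any improvement by a power of $n$ of the deterministic bounds $\sqrt n\le \mathrm{ht}(A)\le 2n$.

Aïdékon, Shi and Wang [ASW25] recently studied two squared Bessel (BESQ) flows, red and blue, which are driven by one white noise and whose dimensions differ by $\delta$. They cut the half-plane along flow lines and use that the noise to the right of the cut is again white. For $\delta\in(0,2)$, this uncovers a stable Lévy process. We apply the same pair of flows and the same cutting principle at $\delta=2$, where they govern the height of directed animals.

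**Red and blue lines in a random heap.** Viennot [Vi86] encoded a directed animal by a partially ordered set, called a heap of dimers, in which the height becomes the length of the longest chain. We work with an infinite random heap. The dimers below a given dimer are bounded by a critical Galton–Watson process, its blue line. The dimers above it are bounded by the same process with immigration, its red line. Our main results (Theorems 4.4 and 5.1) are the following.

1. There is a constant $\nu$ such that, on both lattices, a uniform animal with $n$ sites has height between $n^{\nu-\varepsilon}$ and $n^{\nu+\varepsilon}$ with probability $1-O(n^{-q})$, for all $\varepsilon,q>0$.
2. This constant satisfies $\frac12<\nu<1$.

We do not determine the value of $\nu$.

**Longest paths in related models.** Heaps of dimers are closely related to causal triangulations [DG02]. Our infinite heap is a version of the quarter-plane model of Curien, Hutchcroft and Nachmias [CHN20], who studied its shortest paths by a block renormalisation. The renewal property used below is also a form of the stack argument for sink popping [CPP02].

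Power-law bounds for increasing subsequences of Brownian separable permutons were proved in [BDG24], and the exponent was found in [ABBDS25]. Exact exponents for directed distances in two families of planar maps were obtained in [BG25, BGW26]. Those computations rest on exact decompositions for which we know no analogue here. The plan of proving that an exponent exists by comparing two scales is familiar from Liouville quantum gravity [DZZ19].

**Strategy of the proof.** Cutting along flow lines splits a strip of $N$ levels into i.i.d. blocks, whose longest chains have mean of order $h(N)$. We show that $h$ grows faster than $N^{1+c}$, because a chain can select the part of the strip where the flow is widest. It grows more slowly than $N^{2-c}$, because a chain must give up one of two incomparable regions.

To compare scales, we mark dimers with probability $r^{-2}$. Up to a small power of $\Lambda$, the ratio $h(\Lambda r)/h(r)$ is the length of the longest chain of marks in a box of size $\Lambda r$. The order between the marks is read from finitely many red and blue lines, which converge jointly to the flows of [ASW25]. Hence this length has a limit as $r\to\infty$, and the existence of the exponent follows.

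**Outlook.** The proof expresses $\nu$ through the longest chain of Poisson points in the order defined by the flows of dimensions $0$ and $2$. It would be interesting to compute $\nu$ from this description, and to know whether $n^{-\nu}\mathrm{ht}$ converges in law.

**Organization of the paper.** Section 2 introduces the heap and its flows. Section 3 bounds the growth of $h$, and Section 4 proves that $h$ has an exponent. Section 5 applies this to directed animals.

Throughout, $c$ and $C$ are positive constants that may change from line to line, and $\mathcal N:=\{1,3,9,\dots\}$.

## 2 Heaps and branching flows

### 2.1 Preliminaries on heaps

A *heap* is a partially ordered set whose elements, the *dimers*, each have a *level* in $\mathbb Z$. Dimers whose levels differ by at most one are comparable, and these comparisons generate the order. For a finite set $S$ of dimers, $H(S)$ is the largest cardinality of a chain in $S$.

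A *pyramid* is a finite heap with a least element, which has level $0$. It is *strict* if any two dimers on the same level are separated by a dimer on an adjacent level. Every pyramid is obtained in a unique way from a strict one by replacing each dimer with a non-empty column of dimers.

Given an animal, assign the level $i-j$ to the site $(i,j)$. Order two sites whose levels differ by at most one according to $i+j$, and take the transitive closure.

**Proposition 2.1** ([Vi86, BR02]; see also [Dh82, GV88]). *This map is a bijection from triangular-lattice animals to pyramids, and from square-lattice animals to strict pyramids. There are $\binom{2n-1}{n}$ pyramids and $(1+o(1))\,3^n/\sqrt{3\pi n}$ strict pyramids with $n$ dimers.*

The quantity $i+j$ increases strictly along a chain, and a lattice path from the origin is a chain. Therefore
$$\tfrac12\,\mathrm{ht}(A)\le H(A)\le \mathrm{ht}(A).\tag{2.1}$$

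### 2.2 Red and blue lines

Let $J\subset\mathbb Z$ be a finite interval. For each $x$ with $x,x+1\in J$, let $\omega_x$ be an infinite word of independent uniform letters from $\{x,x+1\}$. The words are independent.

The heap $\mathcal P_J$ has dimers $(a,x)$, with position $a\ge1$ and level $x\in J$. On each level, the dimers are ordered by position. The dimer $(a,x)$ stands for the $a$-th letter $x$ in $\omega_{x-1}$ and in $\omega_x$, and these words order the dimers on adjacent levels. We write $\mathcal P_N$ when $J=\{1,\dots,N\}$. The law of $\mathcal P_J$ is invariant under reflection of $J$.

Let $G_x(a)$ be the number of letters $x+1$ before the $a$-th letter $x$ in $\omega_x$, with $G_x(0)=0$. The increments of $G_x$ are independent and equal $k\ge0$ with probability $2^{-k-1}$. They have mean $1$ and variance $2$. The *blue line* and the *red line* from $(a,x)$ are defined for $y\ge x$ by $\mathcal B_{x,x}(a)=\mathcal R_{x,x}(a)=a$ and
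$$\mathcal B_{x,y+1}(a)=G_y(\mathcal B_{x,y}(a)),\qquad \mathcal R_{x,y+1}(a)=G_y(\mathcal R_{x,y}(a))+1.$$
For $y\le x$ they are defined by reflection.

**Lemma 2.2.** *The relations above generate a partial order. For $y\ne x$,*
$$(b,y)\prec(a,x)\iff b\le\mathcal B_{x,y}(a),\qquad (a,x)\prec(b,y)\iff b\ge\mathcal R_{x,y}(a).$$
*In particular, for an interval $J'\subset J$, the order of $\mathcal P_{J'}$ is the one induced by $\mathcal P_J$.*

*Proof.* Consider a sequence of generating relations that starts and ends on level $x$. If it goes above $x$, take a maximal run on its highest level $y$. The two neighbours of this run lie on level $y-1$, and $\omega_{y-1}$ shows that they are in increasing order. So the run can be deleted. The same holds below $x$.

It follows that the sequence ends at a larger position than it starts. Hence there are no cycles, and every relation is realised by a sequence with monotone levels. The formulas follow because each $G_y$ is non-decreasing. ∎

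Let $Z_k$ be generation $k$ of the Galton–Watson process with the above geometric law and one ancestor. By induction,
$$\mathbb E\,s^{Z_k}=1-\frac{1-s}{1+k(1-s)},\qquad \mathbb E\,s^{\mathcal R_{x,x+k}(1)}=\frac{s}{1+k(1-s)}.\tag{2.2}$$
Thus $\mathbb P(Z_k>0)=1/(k+1)$, and $\mathcal R_{x,x+k}(1)$ is geometric on $\{1,2,\dots\}$ with mean $k+1$. By the branching property, $\mathcal B_{x,x+k}(a)$ is a sum of $a$ independent copies of $Z_k$. Likewise, the increments of $a\mapsto\mathcal R_{x,x+k}(a)$ are independent copies of $Z_k$, independent of $\mathcal R_{x,x+k}(1)$.

**Lemma 2.3.** *For integers $a,N\ge1$ and $u>0$,*
$$\mathbb P\Big(\max_{k\le N}\mathcal R_{x,x+k}(a)\ge u\Big)\le3e^{a/N-u/(3N)},\qquad \mathbb P\Big(\min_{k\le N}\mathcal B_{x,x+k}(a)\le \frac a4\Big)\le e^{-a/(8N)}.$$
*The first bound also holds for blue lines.*

*Proof.* For $s=1+1/(2N)$, the process $s^{\mathcal R}$ is a submartingale, and (2.2) bounds its mean after $N$ steps by $3e^{a/N}$. For $s=1-1/(2N)$, the process $s^{\mathcal B}$ is a submartingale whose mean after $N$ steps is $(1-1/(3N))^a$. Doob's inequality gives both bounds. Finally, $\mathcal B\le\mathcal R$. ∎

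### 2.3 Decomposition along stopping ideals

An *ideal* is a finite downward closed subset $\Gamma$ of $\mathcal P_J$. We identify it with the vector $(\Gamma_x)_{x\in J}$ of its numbers of dimers on each level. The ideal ${\downarrow}e:=\{f:f\preceq e\}$ is bounded by the blue lines from $e$.

Say that a vector $\gamma$ *uses* the first $\gamma_x+\gamma_{x+1}$ letters of each word $\omega_x$. These letters determine whether $\gamma$ is an ideal, and they determine its order if it is.

A random ideal $\Gamma$ is a *stopping ideal* if every event $\{\Gamma=\gamma\}$ is determined by the letters that $\gamma$ uses, together with an auxiliary random element independent of $\mathcal P_J$. For a deterministic dimer $e$, the ideal ${\downarrow}e$ is a stopping ideal, and so is a finite union of such ideals. The next statement is the discrete counterpart of the decomposition in [ASW25, Section 2.2].

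**Proposition 2.4.** *Let $\Gamma$ be a stopping ideal of $\mathcal P_J$.*

1. *After shifting positions, $\mathcal P_J\setminus\Gamma$ is a copy of $\mathcal P_J$. It is independent of $\Gamma$, of the letters that $\Gamma$ uses, and of the auxiliary element.*
2. *The number $w(\Gamma):=\mathbb E\,\Gamma_x$ does not depend on $x\in J$.*
3. *For an interval $J'\subset J$, the set $\Gamma\cap\mathcal P_{J'}$ is a stopping ideal of $\mathcal P_{J'}$.*

*Proof.* Given $\{\Gamma=\gamma\}$ and the letters used, the remaining letters are still independent and uniform. This is (1).

The variable $T=\Gamma_x+\Gamma_{x+1}$ is a stopping time for $\omega_x$, once the other words and the auxiliary element are included in the initial $\sigma$-field. Wald's identity gives $\mathbb E\Gamma_x=\frac12\mathbb ET=\mathbb E\Gamma_{x+1}$, which is (2).

For (3), add the words outside $J'$ to the auxiliary element. ∎

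We call $w(\Gamma)$ the *width* of $\Gamma$. By (1), we may remove a stopping ideal and then a stopping ideal of the remainder. Their union is a stopping ideal, and the widths add.

### 2.4 Convergence to coupled BESQ flows

Let $\mathcal W$ be a white noise on $\mathbb R_+\times\mathbb R$. For $a\ge0$, $x\in\mathbb R$ and $d\ge0$, the equation
$$S_y=a+2\int_x^y\mathcal W([0,S_t],\mathrm dt)+d\,(y-x),\qquad y\ge x,\tag{2.3}$$
has a pathwise unique strong solution [DL12]. The solutions with $d=0$ and $d=2$ are the blue and red lines of [ASW25, Section 3.1] on the negative levels, for $\delta=2$.

Given $r\ge1$, mark each dimer independently with probability $r^{-2}$. Let $Q(S)$ be the largest cardinality of a chain of marked dimers in $S$.

**Proposition 2.5.** *Fix integers $K,\Lambda\ge1$. Let $N=\Lambda r$ and $W=\{1,\dots,KN\}\times\{1,\dots,N\}\subset\mathcal P_N$. Then $\mathbb E\,Q(W)$ has a finite limit as $r\to\infty$.*

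*Proof.* The number of marks in $W$ is binomial with mean $K\Lambda^2$. It converges in law, is bounded in $L^2$, and dominates $Q(W)$. So it suffices to show that, given that there are $m$ marks, the order between them converges in law. Divided by $N$, the marks converge to independent uniform points $(a_i,x_i)$ of $[0,K]\times[0,1]$. They are independent of the words.

Condition on the marks, and let their rescaled coordinates converge to points with distinct levels. Consider the $2m$ upward blue and red lines from the marks. Between two consecutive starting levels, the lines already started form a Markov chain. A blue increment has conditional mean $0$ and a red one has conditional mean $1$. Lines at positions $b$ and $b'$ have increments with covariance $2\min(b,b')$, and the fourth moment of an increment is $O(1+b^2)$.

Multiply positions by $2/N$ and levels by $1/N$. The limiting martingale problem has drifts $0$ and $2$ and covariances $4\min(S,S')$. Any solution of it can be realised as a system of solutions of (2.3) with one common white noise [EM90]. By pathwise uniqueness the problem is well posed, and the lines converge jointly by [EK86, Theorem 7.4.1].

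If $x_i<x_j$, Lemma 2.2 determines the relation between marks $i$ and $j$ by comparing the position of mark $j$ with the two lines from mark $i$. In the limit, ties have probability zero, because $a_j$ has a density and is independent of these lines and of $x_j$. Hence the order converges in law. ∎

## 3 Chains in a strip

### 3.1 Blocks and the growth rate

The *upward sweep* of $\mathcal P_N$ is the ideal
$$U:={\downarrow}\big(\mathcal R_{1,N}(1),N\big).$$
It is the smallest ideal containing a chain that visits the levels $1,\dots,N$ in this order, so it is a stopping ideal. The *downward sweep* is defined by reflection.

A *block* is an upward sweep followed by the downward sweep of the remainder. Removing blocks successively partitions $\mathcal P_N$ into i.i.d. blocks $Y_1,Y_2,\dots$. We write $Y=Y_1$.

**Lemma 3.1.** *The following hold, with constants independent of $N$.*

1. *$w(Y)=2N$, and $\mathbb P(\max_xY_x\ge tN)\le Ce^{-ct}$ for $t\ge0$.*
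2. *Every dimer removed before a block precedes every dimer left after it. In particular, all of $Y_j$ precedes all of $Y_k$ when $k\ge j+2$.*
3. *$\mathbb P\big(\sum_{i\le k}(Y_i)_N\le kN/2\big)\le e^{-ck}$ for $k\ge1$.*

*Proof.* The variable $U_N$ is geometric with mean $N$, so $w(U)=N$. If $U_N<a$, then no dimer on the downward red line from $(a,N)$ belongs to $U$. Lemma 2.3 with $a=\lceil tN/6\rceil$ therefore gives an exponential tail for $\max_xU_x/N$. The same holds for the downward sweep, which proves (1).

A block contains a chain that visits the levels $1,\dots,N$ and then $N,\dots,1$. An earlier dimer precedes the first visit of this chain to its level, and a later dimer follows the second visit to its level. This proves (2).

Finally, the sum in (3) dominates a sum of $k$ independent geometric variables with mean $N$. The probability is thus at most that of a binomial variable with parameters $\lfloor kN/2\rfloor$ and $1/N$ being at least $k$. Chernoff's bound concludes. ∎

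Define
$$v(N):=\inf_\Gamma\frac{\mathbb EH(\Gamma)}{w(\Gamma)},\qquad h(N):=Nv(N),$$
where the infimum is over the stopping ideals of $\mathcal P_N$ with $0<w(\Gamma)<\infty$. Each level is a chain, so $v(N)\ge1$. By Proposition 2.4(3), $v$ is non-decreasing.

**Proposition 3.2.** *Every stopping ideal $\Gamma$ of $\mathcal P_N$ with finite width satisfies*
$$v(N)\,w(\Gamma)\le\mathbb EH(\Gamma)\le v(N)\big(w(\Gamma)+2N\big).$$
*In particular, $2h(N)\le\mathbb EH(Y)\le4h(N)$.*

*Proof.* Only the second inequality needs proof. Let $\Gamma'$ be a stopping ideal with $0<w(\Gamma')<\infty$. In the same heap we build two ideals. The ideal $A_m$ is obtained by removing, $m$ times in succession, a copy of $\Gamma$ followed by a block. The ideal $A'_k$ is obtained by removing $k$ successive copies of $\Gamma'$.

Fix $\theta>(w(\Gamma)+2N)/w(\Gamma')$ and let $k=\lceil\theta m\rceil$. The law of large numbers on each level shows that almost surely $A_m\subset A'_k$ for large $m$.

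By Lemma 3.1(2), chains in the $m$ copies of $\Gamma$ can be concatenated, so $H(A_m)$ is at least the sum of their heights. On the other hand, $H(A'_k)$ is at most the sum of the heights of the $k$ copies of $\Gamma'$. Dividing by $m$ gives $\mathbb EH(\Gamma)\le\theta\,\mathbb EH(\Gamma')$. Now optimise over $\theta$ and $\Gamma'$. ∎

### 3.2 A lower bound and moment estimates

**Proposition 3.3.** *There is $\eta>0$ such that $h(3N)\ge3^{1+\eta}h(N)$ for all $N\ge1$.*

*Proof.* Let $\ell=AN$, with an integer $A\ge1$ to be chosen. In $\mathcal P_{3N}$, put $\Gamma={\downarrow}(\ell,N)$ and $Z=\mathcal B_{N,2N+1}(\ell)$.

Condition on $\omega_N,\dots,\omega_{2N}$, which determine $Z$. The trace of $\Gamma$ on the lowest $N$ levels is a stopping ideal of width $\ell$. Its trace on the highest $N$ levels is the ideal generated there by $(Z,2N+1)$, which has width $Z$. Thus
$$\mathbb EH(\Gamma)\ge v(N)\,\mathbb E\max(\ell,Z)=v(N)\big(\ell+\tfrac12\mathbb E|Z-\ell|\big).$$

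The variable $Z$ is a sum of $\ell$ copies of $Z_{N+1}$, so it has variance $2\ell(N+1)$. By (2.2), $\mathbb EZ_{N+1}^4\le CN^3$, and hence $\mathbb E(Z-\ell)^4\le C\ell^2N^2$. Hölder's inequality gives $\frac12\mathbb E|Z-\ell|\ge c\sqrt{\ell N}$, with $c$ independent of $A$ and $N$.

Proposition 3.2, applied in $\mathcal P_{3N}$, now yields
$$v(3N)(A+6)\ge v(N)(A+c\sqrt A).$$
Choose $A$ with $c\sqrt A\ge12$. ∎

**Proposition 3.4.** *For every $p\ge2$ there is $C_p$ with the following property. If $N\in\mathcal N$, $A\ge1$, and $\Gamma$ is a stopping ideal of $\mathcal P_N$ with $\|\Gamma_N\|_p\le AN$, then*
$$\|H(\Gamma)\|_p\le C_pA\,h(N).$$
*In particular, $\|H(Y)\|_p\le C_ph(N)$.*

*Proof.* Let $m_p(N):=\|H(Y)\|_p$, which is finite by Lemma 3.1(1). Let $T$ be the index of the last block that meets $\Gamma$, with $T=0$ if $\Gamma$ is empty. Since $\Gamma$ is a stopping ideal, $T$ is a stopping time for the sequence of blocks, with the auxiliary element in the initial $\sigma$-field.

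If $T\ge k+2$, then $\Gamma$ contains the first $k$ blocks. Lemma 3.1(3) therefore gives
$$\mathbb P(T\ge k+2)\le\mathbb P(\Gamma_N\ge kN/2)+e^{-ck},$$
so that $\|T\|_p\le C_pA$.

We use Burkholder's inequality [Bu73]: for non-negative adapted variables $X_i$,
$$\Big\|\sum X_i\Big\|_p\le C_p\Big\|\sum\mathbb E[X_i\mid\mathcal F_{i-1}]\Big\|_p+C_p\Big(\sum\mathbb EX_i^p\Big)^{1/p}.$$
With $X_i=H(Y_i)\mathbf 1_{\{T\ge i\}}$, it gives
$$\|H(\Gamma)\|_p\le C_p\big(A\,h(N)+A^{1/p}m_p(N)\big).\tag{3.1}$$
It remains to show that $m_p/h$ is bounded on $\mathcal N$. For this we may assume $p\ge2/\eta$.

Let $M\in\mathcal N$, and cut the first block of $\mathcal P_{MN}$ into $M$ strips of $N$ levels. By Proposition 2.4(3) and Lemma 3.1(1), each piece satisfies (3.1) with $A=C_pM$. The height of the block is at most the sum of the heights of the pieces. Since $h(MN)\ge M^{1+\eta}h(N)$,
$$\frac{m_p(MN)}{h(MN)}\le C_pM+C_pM^{-\eta/2}\,\frac{m_p(N)}{h(N)}.$$
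Fix $M$ so large that $C_pM^{-\eta/2}\le\frac12$, and iterate. ∎

### 3.3 An upper bound

**Proposition 3.5.** *There are $M\in\mathcal N$ and $\eta'>0$ such that $h(MN)\le(1-\eta')M^2h(N)$ for all $N\in\mathcal N$.*

*Proof.* Let $M\ge9$ and $L=MN$. Split $\mathcal P_L$ into strips $S_1,\dots,S_M$ of $N$ levels. Put
$$\Gamma^-={\downarrow}(L,1),\qquad\Gamma^+={\downarrow}(L,L),\qquad\Gamma=\Gamma^-\cup\Gamma^+,$$
so that $L\le w(\Gamma)\le2L$. Define
$$X^-:=\sum_{j\le M/9}H(\Gamma^-\cap S_j),\qquad E^-:=\Big\{X^-\ge\frac{MLv(N)}{18},\ \ \Gamma^-_{L/3}=0\Big\}.$$

We claim that $\mathbb P(E^-)\ge c_1$ for a constant $c_1>0$ independent of $M$ and $N$. Proposition 3.2 gives $\mathbb EX^-\ge MLv(N)/9$. Since $\|\Gamma^-_x\|_2\le2L$ for every $x$, Proposition 3.4 gives $\|X^-\|_2\le CMLv(N)$. By the Paley–Zygmund inequality, the first condition in $E^-$ has probability at least some $c_0>0$.

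By Markov's inequality, with probability at least $c_0/2$ this condition holds and $\Gamma^-_{L/9}\le2L/c_0$. This event depends only on the words $\omega_x$ with $x<L/9$. Given these words, the blue line dies out in the next $2L/9$ steps with probability
$$\Big(1+\frac9{2L}\Big)^{-\Gamma^-_{L/9}}\ge e^{-9/c_0}.$$
This proves the claim.

Define $X^+$ and $E^+$ by reflection. The events $E^-$ and $E^+$ depend on disjoint sets of words. When both occur, $\Gamma^-$ and $\Gamma^+$ are disjoint ideals, so every chain in $\Gamma$ avoids one of them. Hence
$$H(\Gamma)\le\sum_{j=1}^MH(\Gamma\cap S_j)-\frac{MLv(N)}{18}\,\mathbf 1_{E^-\cap E^+}.$$
Take expectations, apply Proposition 3.2 in each strip, and divide by $w(\Gamma)$. We obtain
$$v(L)\le Mv(N)\Big(1+\frac2M-\frac{c_1^2}{36}\Big).$$
Choose $M$ large. ∎

## 4 Existence of the exponent

### 4.1 A dichotomy for convex sets

Let $r\in\mathcal N$, and let $K,\Lambda$ be integers with $4\le K\le\Lambda$. Split $\mathcal P_{\Lambda r}$ into $\Lambda$ *layers* of $r$ levels, and split each layer into its own blocks. Mark dimers with probability $r^{-2}$, as in Section 2.4.

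An ideal of $\mathcal P_{\Lambda r}$ is *admissible* if it has at most $\Lambda^2r$ dimers on every level. The first $4\Lambda^2+1$ blocks of each layer are called *relevant*. We write $[e,f]:=\{g:e\preceq g\preceq f\}$.

Let $\mathcal G$ be the event that the following four conditions hold.

- **(G1)** In each layer, the first $4\Lambda^2$ blocks have more than $\Lambda^2r$ dimers on the top level.
- **(G2)** Each relevant block has at most $Kr$ dimers on every level, height at most $Kh(r)$, and at most $K^2$ marks.
- **(G3)** The union of any $K$ consecutive relevant blocks of a layer contains a mark, a chain of at least $h(r)$ dimers, and at least $r^2$ dimers.
- **(G4)** If $e\prec f$ lie in an admissible ideal and their levels differ by at least $K^4r$, then $[e,f]$ has at least $2K^2r$ dimers on some level.

**Lemma 4.1.** *For all $b,q\ge1$ there is $C$ such that $\mathbb P(\mathcal G^c)\le CK^{-q}$ whenever $\Lambda\le K^b$, uniformly in $r\in\mathcal N$.*

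*Proof.* There are at most $5K^{3b}$ relevant blocks. Condition (G1) follows from Lemma 3.1(3). For (G2), use Lemma 3.1(1), Proposition 3.4 with $p$ large, and Chernoff's bound for the marks among at most $Kr^2$ dimers.

A block has mean height at least $2h(r)$ and mean cardinality $2r^2$. Both quantities have second moments comparable to their squared means. By the Paley–Zygmund inequality, a single block has each of the three properties in (G3) with probability at least $c$. The blocks of a layer are independent, so (G3) fails with probability at most $CK^{3b}e^{-cK}$.

For (G4), by reflection we may assume that $f$ has the higher level. Put $s=2K^2r$, so that $(K+2)s\le K^4r$. Let $x_0$ be the first multiple of $s$ at or above the level of $e$, and let $x_j=x_0+js$. Let $e_j$ be the dimer of level $x_j$ on the red line from $e$. Then
$$e\preceq e_0\prec e_1\prec\dots\prec e_{K+1}\preceq f.$$

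By admissibility, the position of $e_1$ belongs to
$$\mathcal Z(x_0):=\{\mathcal R_{x_0,x_1}(a):1\le a\le\Lambda^2r\}.$$
Two neighbouring red lines are still distinct after $s$ steps with probability $1/(s+1)$. Hence $\mathbb E|\mathcal Z(x_0)|\le1+\Lambda^2$. This set depends only on the words $\omega_x$ with $x<x_1$.

Fix $x_0$, condition on these words, and fix $e_1$. For $1\le j\le K$, the interval $[e_j,e_{j+1}]$ contains every dimer of level $x_j$ that follows $e_j$ and whose red line merges with that of $e_j$ within $s$ steps. Given the words $\omega_x$ with $x<x_j$, this interval therefore has at least $s$ dimers on level $x_j$ with probability at least
$$\Big(1-\frac1{s+1}\Big)^{s-1}\ge e^{-1}.$$
All $K$ attempts fail with probability at most $(1-e^{-1})^K$. Summing over $e_1$, over the at most $\Lambda$ values of $x_0$, and over the two directions bounds the failure probability of (G4) by $2\Lambda(1+\Lambda^2)(1-e^{-1})^K$. ∎

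A set $S$ is *convex* if $[e,f]\subset S$ whenever $e,f\in S$.

**Lemma 4.2.** *Assume that $\mathcal G$ holds. Let $S$ be a convex subset of an admissible ideal, and suppose that $S$ has a greatest element. Then at least one of the following holds.*

1. *$S$ contains a mark, $H(S)\ge h(r)$, and $|S|\ge r^2$.*
2. *$S$ contains at most $K^8$ marks, $H(S)\le K^7h(r)$, and $|S|\le K^7r^2$.*

*Proof.* By (G1) and Lemma 3.1(2), an admissible ideal meets only relevant blocks.

Suppose that $S$ meets at least $K+4$ blocks of one layer. By convexity and Lemma 3.1(2), it contains $K$ consecutive blocks. Then (G3) gives (1).

Suppose now that $S$ meets at most $K+3$ blocks of each layer. By (G2), it has at most $(K+3)Kr<2K^2r$ dimers on each level. By (G4), all its dimers are within $K^4r$ levels of its greatest element. Thus $S$ meets at most $(2K^4+2)(K+3)\le K^6$ blocks, and (G2) gives (2). ∎

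**Corollary 4.3.** *On $\mathcal G$, every admissible ideal $\Gamma$ satisfies*
$$\frac{H(\Gamma)}{h(r)}\le2K^7\big(Q(\Gamma)+1\big),\qquad Q(\Gamma)\le2K^8\Big(\frac{H(\Gamma)}{h(r)}+1\Big).$$

*Proof.* Cut a longest chain of $\Gamma$ into consecutive segments of $\lfloor K^7h(r)\rfloor+1$ dimers, and discard an incomplete last segment. The interval between the endpoints of a segment cannot satisfy alternative (2) of Lemma 4.2, so it contains a mark. These intervals are disjoint and ordered, so one mark from each gives a chain. This proves the first bound.

For the second, cut a longest chain of marks into segments of $K^8+1$ marks. Each corresponding interval contains a chain of at least $h(r)$ dimers, and these chains can be concatenated. ∎

### 4.2 Comparison of scales

**Theorem 4.4.** *The limit*
$$z:=\lim_{N\to\infty,\ N\in\mathcal N}\frac{\log h(N)}{\log N}$$
*exists, and $1<z<2$.*

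*Proof.* Fix $\varepsilon\in(0,\frac14)$. Let $\Lambda\in\mathcal N$ be large and put $K=\lceil\Lambda^\varepsilon\rceil$. For $r\in\mathcal N$ and $N=\Lambda r$, consider in $\mathcal P_N$ the sets
$$\Gamma={\downarrow}(N,1),\qquad W=\{1,\dots,KN\}\times\{1,\dots,N\},\qquad\Gamma'={\downarrow}(4KN,1).$$
Let $\mathcal G'$ be the event that $\mathcal G$ holds, that $\Gamma\subset W\subset\Gamma'$, and that $\Gamma'$ is admissible. By Lemmas 2.3 and 4.1, the probability of its complement decays faster than any power of $\Lambda$, uniformly in $r$.

On $\mathcal G'$, Corollary 4.3 gives
$$\frac{H(\Gamma)}{h(r)}\le2K^7\big(Q(W)+1\big),\qquad Q(W)\le2K^8\Big(\frac{H(\Gamma')}{h(r)}+1\Big).\tag{4.1}$$
Propositions 3.2 and 3.4 give
$$\mathbb EH(\Gamma)\ge h(N),\qquad\|H(\Gamma)\|_2\le Ch(N),\qquad\mathbb EH(\Gamma')\le6Kh(N).$$
Counting marks gives $\|Q(W)\|_2\le2K\Lambda^2$.

By the Cauchy–Schwarz inequality, for $\Lambda$ large the complement of $\mathcal G'$ contributes at most $h(N)/2$ to $\mathbb EH(\Gamma)$, and at most $1$ to $\mathbb EQ(W)$. Taking expectations in (4.1), and using $h(r)\le h(N)$, we obtain for all $r\in\mathcal N$
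$$\frac{\mathbb EQ(W)+1}{16K^9}\le\frac{h(\Lambda r)}{h(r)}\le4K^7\big(\mathbb EQ(W)+1\big).$$

By Proposition 2.5, $\mathbb EQ(W)$ converges as $r\to\infty$. So all limit points of $h(\Lambda r)/h(r)$ lie in an interval whose endpoints have ratio $64K^{16}$. Multiply these ratios along $r=\Lambda^j$, and use the monotonicity of $h$ for the other elements of $\mathcal N$. This gives
$$\limsup_{N\in\mathcal N}\frac{\log h(N)}{\log N}-\liminf_{N\in\mathcal N}\frac{\log h(N)}{\log N}\le\frac{\log(64K^{16})}{\log\Lambda}.$$
The right-hand side tends to $16\varepsilon$ as $\Lambda\to\infty$. Since $\varepsilon$ is arbitrary, the limit exists. Proposition 3.3 gives $z>1$, and Proposition 3.5 gives $z<2$. ∎

## 5 Application to directed animals

**Theorem 5.1.** *Let $\nu:=z/2\in(\frac12,1)$. Let $A_n$ be a uniform directed animal with $n$ sites, on the square or the triangular lattice. For all $\varepsilon,q>0$,*
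$$\mathbb P\big(n^{\nu-\varepsilon}\le\mathrm{ht}(A_n)\le n^{\nu+\varepsilon}\big)=1-O(n^{-q}).$$
*In particular, $\mathbb E\,\mathrm{ht}(A_n)=n^{\nu+o(1)}$.*

*Proof.* By (2.1), it is enough to prove the statement for $H$. Call a pyramid $A$ with $n$ dimers *$\varepsilon$-bad* if $H(A)\notin[n^{\nu-\varepsilon},n^{\nu+\varepsilon}]$, and let $b_n(\varepsilon)$ be the number of such pyramids. We first show that
$$4^{-n}b_n(\varepsilon)=O(n^{-q})\qquad\text{for all }\varepsilon,q>0.\tag{5.1}$$

Let $J\supset\{-n,\dots,n\}$. For a pyramid $A$ with $n$ dimers, let $A^*$ be the heap with the reversed order. It has a greatest element on level $0$, and $H(A^*)=H(A)$.

The event that $\mathcal P_J$ has an ideal isomorphic to $A^*$ prescribes exactly $2n$ letters, two for each dimer. Its probability is therefore $4^{-n}$. These events are disjoint for different $A$, because at most one dimer $e$ of level $0$ satisfies $|{\downarrow}e|=n$. Consequently, for any set $\mathcal A$ of pyramids with $n$ dimers,
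$$4^{-n}|\mathcal A|=\mathbb P\big(\mathcal P_J\text{ has an ideal isomorphic to }A^*\text{ for some }A\in\mathcal A\big).\tag{5.2}$$

Fix a small $\beta>0$, and put $K=\lceil n^\beta\rceil$ and $\Lambda=2n+1$. For $r\in\mathcal N$, let $J$ be an interval of $\Lambda r$ levels that contains $\{-n,\dots,n\}$, and apply Section 4.1 after a translation. An ideal ${\downarrow}e$ with $n$ dimers is admissible and convex. We use Lemma 4.2 with two choices of $r$.

- Let $r$ be the largest element of $\mathcal N$ with $K^7r^2<n$. Alternative (2) is excluded, so on $\mathcal G$ we have $H({\downarrow}e)\ge h(r)=n^{z(1-7\beta)/2+o(1)}$.
- Let $r$ be the smallest element of $\mathcal N$ with $r^2>n$. Alternative (1) is excluded, so on $\mathcal G$ we have $H({\downarrow}e)\le K^7h(r)=n^{z/2+7\beta+o(1)}$.

In both cases, $\mathbb P(\mathcal G^c)=O(n^{-q})$ for every $q$, by Lemma 4.1. Take $\beta<\varepsilon/8$, and apply (5.2) first to the pyramids that are too low and then to those that are too high. This proves (5.1).

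There are at least $c\,4^nn^{-1/2}$ pyramids with $n$ dimers. So (5.1) proves the theorem on the triangular lattice.

For the square lattice, let $s_n$ be the number of $\varepsilon$-bad strict pyramids with $n$ dimers, and put $k=\lceil\log n\rceil$. In such a pyramid, replace each dimer with a column of between $1$ and $k$ dimers. The size and the height are each multiplied by a factor in $[1,k]$. Hence the resulting pyramid is $\varepsilon/2$-bad when $n$ is large.

Give a pyramid with $m$ dimers the weight $4^{-m}$. For $n$ large, the pyramids obtained from one strict pyramid have total weight
$$\Big(\sum_{j=1}^k4^{-j}\Big)^n=3^{-n}(1-4^{-k})^n\ge\tfrac12\,3^{-n}.$$
Different strict pyramids give disjoint families. By (5.1),
$$\tfrac12\,3^{-n}s_n\le\sum_{m=n}^{kn}4^{-m}\,b_m(\varepsilon/2)=O(n^{-q})$$
for every $q$. There are at least $c\,3^nn^{-1/2}$ strict pyramids with $n$ dimers, which proves the theorem on the square lattice.

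The statement about the expectation follows because $\mathrm{ht}(A_n)\le2n$. ∎
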